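\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem 1.1}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\spinc}{spin$^c$}

\title[Mapping class groups need not be residually finite]{Smooth Mapping Class Groups of Simply Connected 4-Manifolds Need Not Be Residually Finite}
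\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The topological mapping class group of a closed, simply connected 4-manifold is a group of integer matrices, and so it is linear and residually finite. We prove that both properties can fail in the smooth category. For every $n \geq 11$, we construct an exotic diffeomorphism of $2\CP \# n\CPb$ that has infinite order and is killed by every finite quotient and every finite dimensional representation of the mapping class group. It is detected by stretching the necks of two fibrewise connected sums, with a decay estimate like those of Bauer \cite{Bauer} and Tomlin \cite{Tomlin}.
\end{abstract}

\maketitle

\section{Introduction}

The mapping class group $\M(X)$ of a closed, oriented, smooth manifold $X$ is the group of smooth isotopy classes of orientation preserving diffeomorphisms. The intersection $\Res(X)$ of its finite index subgroups is called its finite residual, and $\M(X)$ is residually finite when $\Res(X)$ is trivial. Grossman \cite{Grossman} proved that this is the case for surfaces. For simply connected manifolds of dimension at least six, Sullivan \cite{Sullivan} showed that $\M(X)$ is commensurable with an arithmetic group up to finite kernel, hence $\Res(X)$ is finite. Krannich and Randal-Williams \cite{KRW} used a theorem of Deligne to show that this finite group can be non-trivial.

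For a simply connected 4-manifold, the topological mapping class group is the automorphism group of the intersection form \cite{Freedman, Perron, Quinn, GGHKP}. It is therefore linear and residually finite. The smooth group is much less well understood. Ruberman \cite{Rub98, Rub99} found the first exotic diffeomorphisms, meaning those that are continuously but not smoothly isotopic to the identity. Baraglia \cite{Baraglia} and Konno \cite{KonnoInf} proved that $\M(X)$ need not be finitely generated, Qiu \cite{Qiu} constructed exotic diffeomorphisms with $b^+ = 2$, and Kang-Park-Taniguchi \cite{KPT} recently found one on $S^4$. A survey is given in \cite{KonnoSurvey}. None of these results decides whether $\M(X)$ is always residually finite, or always linear, and to our knowledge both questions have remained open.

Our tool for detecting diffeomorphisms is related to connected sum formulas. Bauer \cite{Bauer} computed the stable cohomotopy invariant of a connected sum by lengthening the neck and exploiting the exponential decay of monopoles along it. Tomlin \cite{Tomlin} carried this method over to families, proving that the families Bauer-Furuta class of a fibrewise connected sum is the smash product of the classes of the summands. In this paper, we apply the classical vanishing argument for connected sums to the mapping tori of two reflections and prove the following theorem.

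\begin{theorem}\label{T:Main}
Let $N$ be a closed, negative definite, smooth 4-manifold with $b_1(N) = 0$. Assume that $N$ has a simply connected connected summand $N_0$ with $b_2(N_0) \geq 9$, and let
\[
X = N \# (S^2 \times S^2) \# (S^2 \times S^2).
\]
Then there is an element $f \in \M(X)$ of infinite order that lies in the kernel of every homomorphism from $\M(X)$ to a finite group, and of every finite dimensional representation of $\M(X)$ over any field. Moreover, $\Res(X)$ surjects onto a free abelian group of infinite rank.

In particular, $\M(2\CP \# n\CPb)$ is neither residually finite nor linear for $n \geq 11$.
\end{theorem}

The diffeomorphism $f$ is explicit. Write $X = Z \# (S^2 \times S^2)$. To a suitable class $x \in H_2(Z;\Z)$ of square zero we attach two homologous spheres of square $2$ in $X$, and $f(x)$ is the quotient of the reflections in these spheres. If $x$ is represented by an embedded sphere, then Gabai's light bulb theorem shows that $f(x)$ is trivial. The image of $f(x)$ in a finite group depends only on $x$ modulo some integer. The main new step is to find a class $v$ which is congruent to the class of an embedded sphere modulo every integer, but for which $f(v)$ has an odd families Seiberg-Witten invariant.

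Several ingredients are due to others. Ruberman \cite{Rub98} introduced the comparison of reflections belonging to different connected sum decompositions, and the invariant that we use for $b^+ = 2$ is of the kind studied in \cite{Baraglia, Qiu}. The use of the light bulb theorem after a stabilisation follows \cite{AKMRS}. The class $v$ lies across a wall in the positive cone, and these walls also account for the theorem of Friedman-Morgan \cite{FM} that the diffeomorphisms of $\CP \# 10\CPb$ realise a subgroup of infinite index in the automorphism group of the intersection form. Finally, our invariant depends on a chamber, which the stable cohomotopy class does not record. For this reason we do not quote the formula of \cite{Tomlin}. In Section \ref{S:Neck} we use a similar decay estimate, though not its permutation of necks, to prove directly the case that we need.

\section{The families Seiberg-Witten invariant}\label{S:Invariant}

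In this section and the next, $X$ is any closed, connected, oriented, smooth 4-manifold with $b_1(X) = 0$ and $b^+(X) = 2$. We identify $H_2$ with $H^2$ by Poincar\'e duality, and diffeomorphisms act on all objects by pushforward. Paths are concatenated from left to right and $\bar\alpha$ denotes the reverse of $\alpha$.

\subsection{Counting monopoles along paths}

Fix a \spinc{} structure $\s$ with real first Chern class $c$, whose moduli space has expected dimension
\begin{equation}\label{E:Dim}
d(\s) = \tfrac{1}{4}\left(c^2 - \mathrm{sign}(X)\right) - 3 = -1.
\end{equation}
For a \spinc{} connection $\nabla$, let $F_\nabla$ be the real closed 2-form representing $c$ that is given by the curvature of the determinant line. A parameter is a pair $p = (g, \eta)$, where $g$ is a metric and $\eta$ is a self-dual 2-form. The Seiberg-Witten equations for $p$ are
\[
\mathcal{D}_\nabla \psi = 0, \qquad F_\nabla^+ = q(\psi) + \eta,
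\]
where $q$ is the usual quadratic term, so that $|q(\psi)|$ is a constant multiple of $|\psi|^2$. We call $p$ regular if these equations have no solution.

Let $H^+_g \subset H^2(X;\R)$ be the plane of self-dual harmonic classes and write $x^+_g$ for the projection of a class $x$ to it. Let $[\eta]_g \in H^+_g$ be the harmonic part of $\eta$ and define
\[
\kappa(p) = c^+_g - [\eta]_g.
\]
A reducible solution exists if and only if $\kappa(p) = 0$. Let $\Pi^*$ be the space of parameters with $\kappa(p) \neq 0$. It is connected, and $\kappa$ maps it to the positive cone
\[
\Cone = \{x \in H^2(X;\R) \mid x^2 > 0\}.
\]
For any positive definite plane $P$, the orthogonal projection $\Cone \to P \setminus \{0\}$ is a homotopy equivalence. After an orientation of $H^+$ is fixed, a loop $\gamma$ in $\Cone$ therefore has a winding number $w(\gamma) \in \Z$.

We use three standard facts about the parameterised moduli space. The first two can be found in \cite{Rub98, LiLiu}. The third is the families wall crossing formula \cite{LiLiu, BK} for a Dirac operator of complex index one.
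\begin{enumerate}
\item[(F1)] Regular parameters are dense. A path $\alpha$ in $\Pi^*$ with regular endpoints has a signed count of solutions $n(\alpha) \in \Z$. The count is additive under concatenation, changes sign under reversal, and vanishes if every parameter on $\alpha$ is regular.
\item[(F2)] If an orientation preserving diffeomorphism $h$ fixes $\s$, then $n(h\alpha) = \pm n(\alpha)$. The sign is positive when $h$ preserves the orientation of $H^+$.
\item[(F3)] There is a sign $\epsilon$ such that $n(\alpha) = \epsilon\, w(\kappa\alpha)$ for every loop $\alpha$.
\end{enumerate}

Let $\T(X) \subset \M(X)$ be the subgroup of classes that fix every \spinc{} structure. These classes act trivially on $H^2(X;\Z)$. Hence if $h \in \T(X)$ and $\alpha$ is a path from $p$ to $hp$, then $\kappa\alpha$ is a loop.

\begin{definition}
For $h \in \T(X)$, choose a regular parameter $p$ and a path $\alpha$ in $\Pi^*$ from $p$ to $hp$. The families Seiberg-Witten invariant of $h$ is
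\[
\SW_\s(h) = n(\alpha) - \epsilon\, w(\kappa\alpha).
\]
\end{definition}

\begin{lemma}\label{L:Hom}
The map $\SW_\s : \T(X) \to \Z$ is a well defined homomorphism. For a fixed $h$, the integer $\SW_\s(h)$ vanishes for all but finitely many $\s$ satisfying \eqref{E:Dim}.
\end{lemma}

\begin{proof}
Independence of $\alpha$ is (F3). If $\beta$ is a path from another regular parameter $p'$ to $p$, then $\beta \cdot \alpha \cdot h\bar\beta$ joins $p'$ to $hp'$. It has the same count as $\alpha$ by (F2), and the same winding number because $\kappa(h\beta) = \kappa\beta$. Thus the choice of $p$ is irrelevant. Concatenating a path for $h$ with the image under $h$ of a path for $h'$ shows that $\SW_\s(hh') = \SW_\s(h) + \SW_\s(h')$. If $h_t$ is an isotopy starting at the identity, then $h_t p$ is a path of regular parameters on which $\kappa$ is constant. Hence $\SW_\s$ only depends on the isotopy class.

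For the second claim, fix a path of metrics $g_\tau$ from $g$ to $hg$ and set $\eta = 0$. The loop of planes $H^+_{g_\tau}$ contracts in the Grassmannian of positive definite planes. Let $\mathcal{K}$ be the compact set of planes occurring in a contraction. For $P \in \mathcal{K}$, write $c_P$ for the projection of $c$ to $P$. The quadratic form $2c_P^2 - c^2$ is positive definite and $c^2$ is fixed by \eqref{E:Dim}. Thus for any bound, all but finitely many $\s$ have $c_P^2$ larger than that bound for every $P \in \mathcal{K}$. For such $\s$, the a priori estimate on $F_\nabla^+$ rules out solutions along $g_\tau$, and the projections $c_P$ contract the loop $\kappa\alpha$ inside $\Cone$.
\end{proof}

\subsection{Chambers and reflections}

Any class $\omega \in \Cone$ has $\omega^+_g \neq 0$ for every metric $g$, and so singles out a chamber.

\begin{definition}
A parameter $p = (g,\eta)$ is $\omega$-admissible if $\kappa(p) + t\omega^+_g \neq 0$ for all $t \geq 0$.
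\end{definition}

For such a parameter, let $\delta_\omega(p)$ be the path that runs in a straight line from $\kappa(p)$ to $\omega^+_g$, and then in a straight line to $\omega$. The first segment lies in $H^+_g \setminus \{0\}$ and the classes on the second have square at least $\omega^2$. Thus $\delta_\omega(p)$ is a path in $\Cone$, and it depends continuously on $p$.

\begin{definition}
Let $h$ be a diffeomorphism fixing $\s$ and $\omega$. An empty path for $(h, \s, \omega)$ is a path from some $p$ to $hp$ that consists of regular, $\omega$-admissible parameters.
\end{definition}

\begin{proposition}\label{P:Odd}
Let $h_1$ and $h_2$ be orientation preserving diffeomorphisms that fix $\s$, with $h_2^{-1}h_1 \in \T(X)$. Assume that both act on $H^2(X;\R)$ as the reflection $R$ in a class $u$ with $u^2 > 0$. Let $\omega_1, \omega_2 \in \Cone$ be orthogonal to $u$, with $\omega_1 \cdot \omega_2 < 0$. If there is an empty path for $(h_i, \s, \omega_i)$ for $i = 1,2$, then $\SW_\s(h_2^{-1}h_1)$ is odd.
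\end{proposition}

\begin{proof}
Let $\alpha_i$ be the empty path from $p_i$ to $h_ip_i$ and choose a path $\beta$ in $\Pi^*$ from $p_1$ to $p_2$. Then
\[
\alpha = \beta \cdot h_2^{-1}\left(\bar\alpha_2 \cdot \bar\beta \cdot \alpha_1\right)
\]
runs from $p_1$ to $h_2^{-1}h_1p_1$. By (F1) and (F2) we have $n(\alpha) = n(\beta) \pm n(\beta)$, which is even. It remains to show that $w(\kappa\alpha)$ is odd.

Set $\delta_i = \delta_{\omega_i}(p_i)$ and note that $\delta_{\omega_i}(h_ip_i) = R\delta_i$. Since all of $\alpha_i$ is $\omega_i$-admissible, $\kappa\alpha_i$ is homotopic relative to its endpoints to $\delta_i \cdot R\bar\delta_i$. Substituting this into the definition of $\alpha$ gives
\[
\kappa\alpha \simeq \kappa\beta \cdot \delta_2 \cdot R\bar\delta_2 \cdot R(\kappa\bar\beta) \cdot R\delta_1 \cdot \bar\delta_1.
\]
This loop is freely homotopic to $\gamma \cdot R\bar\gamma$, where $\gamma = \bar\delta_1 \cdot \kappa\beta \cdot \delta_2$ is a path from $\omega_1$ to $\omega_2$.

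Project to the positive definite plane spanned by $\omega_1$ and $u$. The projection commutes with $R$, which acts on this plane as reflection across the $\omega_1$-axis. It sends $\omega_2$ to a negative multiple of $\omega_1$. Hence $\gamma$ turns through an odd multiple of $\pi$, and $R\bar\gamma$ turns through the same angle. The winding number of $\gamma \cdot R\bar\gamma$ is therefore odd.
\end{proof}

\section{Monopoles on the neck}\label{S:Neck}

Now suppose that $X = (S^2 \times S^2) \# Y$ and that $h$ is a diffeomorphism supported in the punctured manifold $Y^\circ$. The mapping torus of $h$ is a fibrewise connected sum in which one summand is the constant family $S^2 \times S^2$. The formula of \cite{Tomlin} splits off this summand as a smash factor. It has positive scalar curvature, so one expects the family to have no monopoles in a chamber determined by it. We prove this by stretching the neck, as in the classical vanishing theorem for connected sums.

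Let $W$ be the complement of a ball in $S^2 \times S^2$. By \cite{GL}, it has a metric of positive scalar curvature that is a product with a round $S^3$ near the boundary. Choose a path of metrics $g_\tau$ on $Y^\circ$, for $\tau \in [0,1]$, which all equal this product near the boundary and satisfy $g_1 = hg_0$. For $L \geq 2$, we obtain a path of metrics on
\[
X = W \cup \left(S^3 \times [0,L]\right) \cup Y^\circ.
\]
Write $W_t = W \cup (S^3 \times [0,t])$. The scalar curvature of $W_L$ is at least some $s_0 > 0$. In this section, all constants are independent of $L$ and $\tau$.

\subsection{Estimates}

\begin{lemma}\label{L:Decay}
There are positive constants $C$ and $\lambda$ such that every solution $(\nabla, \psi)$ with $\eta = 0$ satisfies
\[
\|F_\nabla^+\|^2_{L^2(W_{L/2})} \leq CLe^{-\lambda L}, \qquad \|F_\nabla\|^2_{L^2(X)} \leq C.
\]
\end{lemma}

\begin{proof}
Let $\Delta = d^*d$. The Weitzenb\"ock formula gives
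\[
\Delta|\psi|^2 + \tfrac{1}{2}\,\mathrm{scal}\,|\psi|^2 + C_1|\psi|^4 \leq 0
\]
with $C_1 > 0$. The scalar curvature is uniformly bounded below, so evaluating at a maximum gives $|\psi|^2 \leq C_0$ on $X$. On $W_L$ we have $(\Delta + \frac{s_0}{2})|\psi|^2 \leq 0$.

Let $\lambda = \sqrt{s_0/2}$. Define $\varphi = 2C_0e^{-\lambda L}\cosh(\lambda t)$ on the neck and extend it over $W$ by its value at $t = 0$. This function is $C^1$ and satisfies $(\Delta + \frac{s_0}{2})\varphi \geq 0$ weakly. Also $\varphi \geq C_0$ on $\partial W_L$. The maximum principle implies that $|\psi|^2 \leq \varphi$ on $W_L$.

In particular $|\psi|^2 \leq 2C_0e^{-\lambda L/2}$ on $W_{L/2}$, whose volume grows linearly with $L$. Since $F_\nabla^+ = q(\psi)$, the first inequality follows. The integral of $\varphi^2$ over $W_L$ and the volume of $Y^\circ$ are uniformly bounded, hence so is $\|F_\nabla^+\|_{L^2(X)}$. The second inequality now follows from $\|F_\nabla\|^2 = 2\|F_\nabla^+\|^2 - c^2$.
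\end{proof}

\begin{lemma}\label{L:Square}
There is a constant $C'$ with the following property. Let $F$ be a closed 2-form on $X$ and let $x \in H^2(S^2 \times S^2;\R)$ be the component of its class in the first summand. Then
\[
x^2 \leq \|F^+\|^2_{L^2(W_{L/2})} + \frac{C'}{L}\|F\|^2_{L^2(X)}.
\]
\end{lemma}

\begin{proof}
Choose $t \in [0, L/2]$ such that the integral of $|F|^2$ over $S^3 \times \{t\}$ is at most $\frac{2}{L}\|F\|^2_{L^2(X)}$. On this slice, $F$ restricts to $d\xi$ for a 1-form $\xi$ with $\|\xi\|_{L^2} \leq C_2\|d\xi\|_{L^2}$, where $C_2$ only depends on the round sphere. Cap off $W_t$ with a ball and extend $F$ over the ball as the derivative of an extension of $\xi$. By Stokes' theorem,
\[
x^2 = \int_{W_t} F \wedge F - \int_{\partial W_t} \xi \wedge d\xi.
\]
The first term is at most $\|F^+\|^2_{L^2(W_{L/2})}$. The second has absolute value at most $\frac{2C_2}{L}\|F\|^2_{L^2(X)}$.
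\end{proof}

\subsection{Fibrewise connected sums in a chamber}

\begin{theorem}\label{T:Neck}
Let $X = (S^2 \times S^2) \# Y$ and let $h$ be a diffeomorphism supported in $Y^\circ$ that fixes $\s$. Write $c = \omega + c_Y$ with $\omega \in H^2(S^2 \times S^2;\R)$ and $c_Y \in H^2(Y;\R)$. If $\omega^2 > 0$, then there is an empty path for $(h, \s, \omega)$.
\end{theorem}

\begin{proof}
Take the path of metrics constructed above, with $\eta = 0$. If some parameter on it has a solution, then Lemmas \ref{L:Decay} and \ref{L:Square} give
\[
\omega^2 \leq CLe^{-\lambda L} + \frac{CC'}{L}.
\]
This is impossible for large $L$, so the path consists of regular parameters.

Suppose that some parameter on the path is not $\omega$-admissible. Then for some $t \geq 0$, the harmonic representative $F$ of $c + t\omega$ is anti-self-dual. Consequently
\[
\|F\|^2_{L^2(X)} = -(1+t)^2\omega^2 - c_Y^2 \leq |c_Y^2|.
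\]
Lemma \ref{L:Square} now gives $\omega^2 \leq (1+t)^2\omega^2 \leq C'|c_Y^2|/L$, which is again impossible for large $L$.
\end{proof}

\section{Reflections and finite quotients}\label{S:Finite}

From now on $X$ is as in Theorem \ref{T:Main}. Write $N = N_0 \# N_1$ and set
\[
Z = N_0 \# (S^2 \times S^2), \qquad X_0 = Z \# (S^2 \times S^2), \qquad X = X_0 \# N_1.
\]
The manifolds $Z$ and $X_0$ are simply connected. Let $a$ and $b$ be the classes of the two factors in the $S^2 \times S^2$ summand of $Z$. In the other summand, let $A$ and $B$ be the two factor spheres and let $D$ be the diagonal. We use the same letters for their homology classes, so that $D = A + B$. All diffeomorphisms and isotopies in this section are supported in the interior of the punctured manifold $X_0^\circ$, and are extended to $X$ by the identity.

By Donaldson's theorem \cite{Donaldson}, applied to $N_0$ and $N_1$, the group $H_2(N;\Z)$ modulo torsion has a basis $e_1, \dots, e_k$ with $e_i \cdot e_j = -\delta_{ij}$ and $e_1, \dots, e_9 \in H_2(N_0;\Z)$.

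\subsection{Wall's diffeomorphisms}

Let $\Lambda \subset H_2(Z;\Z)$ be the subgroup of classes with even square. For $x \in \Lambda$, the Eichler transformation
\begin{equation}\label{E:Eichler}
E_{A,x}(y) = y + (y \cdot A)x - (y \cdot x)A - \tfrac{1}{2}x^2(y \cdot A)A
\end{equation}
is an isometry of the intersection form, and $E_{A,x}E_{A,x'} = E_{A,x+x'}$. Define $E_{B,x}$ in the same way.

\begin{lemma}[Wall \cite{Wall}]\label{L:Wall}
Let $Z$ be any closed, simply connected, oriented 4-manifold and let $x \in H_2(Z;\Z)$ have even square. Then $E_{A,x}$ is induced by a diffeomorphism of $Z \# (S^2 \times S^2)$ that is the identity near $A$ and on a given small ball in $Z$. The same holds with $B$ in place of $A$.
\end{lemma}

The support conditions come from Wall's construction, which we recall. The connected sum is obtained by surgery on a trivial circle in $Z$, and $A$ is the core of the new copy of $D^2 \times S^2$. Move the circle by an isotopy that misses the given ball, sweeps out the class $x$ and returns to its starting position. The framing of the circle is restored because $x^2$ is even. The end of the ambient isotopy can then be taken to fix a neighbourhood of the circle, and it extends over $D^2 \times S^2$ by the identity.

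Fix a basis $x_1, \dots, x_r$ of $\Lambda$. Choose diffeomorphisms $t_{A,i}$ and $t_{B,i}$ that induce $E_{A,x_i}$ and $E_{B,x_i}$ as in Lemma \ref{L:Wall}. For $x = \sum_i m_ix_i$, define
\begin{equation}\label{E:Theta}
\theta_A(x) = t_{A,1}^{m_1} \cdots t_{A,r}^{m_r}, \qquad \theta_B(x) = t_{B,1}^{m_1} \cdots t_{B,r}^{m_r}.
\end{equation}
Then $\theta_A(x)$ is the identity near $A$ and induces $E_{A,x}$, and likewise for $\theta_B(x)$. We will not need to know whether the factors in \eqref{E:Theta} commute up to isotopy.

\subsection{The diffeomorphisms $f(x)$}

The sphere $D$ has square $2$, so a tubular neighbourhood of it supports a generalised Dehn twist $\rho$. It acts on homology as the reflection $y \mapsto y - (y \cdot D)D$. We take the neighbourhood inside the summand that contains $A$ and $B$.

\begin{lemma}\label{L:Twist}
Let $g$ and $g'$ be orientation preserving diffeomorphisms of $X_0^\circ$. If the oriented spheres $g(D)$ and $g'(D)$ are ambiently isotopic, then $g\rho g^{-1}$ is isotopic to $g'\rho g'^{-1}$.
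\end{lemma}

\begin{proof}
After an isotopy, $g^{-1}g'$ preserves $D$ and its orientation. Every orientation preserving diffeomorphism of $S^2$ is isotopic to the identity, and every map $S^2 \to GL^+(2,\R)$ is null-homotopic. By uniqueness of tubular neighbourhoods, a further isotopy makes $g^{-1}g'$ the identity on the support of $\rho$. It then commutes with $\rho$.
\end{proof}

\begin{definition}
For $x \in \Lambda$ with $x^2 = 0$, define elements of $\M(X)$ by
\[
\rho_A(x) = \theta_A(x)\,\rho\,\theta_A(x)^{-1}, \qquad \rho_B(x) = \theta_B(x)\,\rho\,\theta_B(x)^{-1}, \qquad f(x) = \rho_B(x)^{-1}\rho_A(x).
\]
\end{definition}

By \eqref{E:Eichler} we have $E_{A,x}(D) = D + x = E_{B,x}(D)$. Thus $\rho_A(x)$ and $\rho_B(x)$ both act as the reflection in $D + x$, and $f(x)$ acts trivially on the homology of $X_0$. A \spinc{} structure on $X$ is determined by its restrictions to the two summands, and on $X_0$ it is determined by its first Chern class. Hence $f(x) \in \T(X)$.

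We use the simply connected case of Gabai's light bulb theorem.

\begin{theorem}[\cite{Gabai} Theorem 1.2]\label{T:LightBulb}
Let $\Sigma$ and $\Sigma'$ be homologous embedded 2-spheres in a simply connected 4-manifold. Suppose that there is an embedded 2-sphere with trivial normal bundle that meets each of them transversely in exactly one point. Then $\Sigma$ and $\Sigma'$ are ambiently isotopic.
\end{theorem}

\begin{proposition}\label{P:Spherical}
If $x^2 = 0$ and $x$ is represented by a smoothly embedded sphere in $Z$, then $f(x) = 1$.
\end{proposition}

\begin{proof}
The sphere can be moved off the balls used to form the connected sums. Tube it to $D$ along an arc that misses $A \cup B$. The result is an embedded sphere $\Sigma \subset X_0^\circ$ in the class $D + x$, which meets each of $A$ and $B$ transversely in one point.

Since $\theta_A(x)$ is the identity near $A$, the sphere $\theta_A(x)(D)$ also meets $A$ transversely in one point. It is therefore isotopic to $\Sigma$ by Theorem \ref{T:LightBulb}. The same argument with $B$ shows that $\theta_B(x)(D)$ is isotopic to $\Sigma$. Now Lemma \ref{L:Twist} gives $\rho_A(x) = \rho_B(x)$.
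\end{proof}

\subsection{Approximation by spheres}

Define
\begin{equation}\label{E:v}
v = 8a + 9b - 4(e_1 + \cdots + e_9) \in H_2(Z;\Z).
\end{equation}
Note that $v^2 = 144 - 144 = 0$.

\begin{lemma}\label{L:Approx}
For every integer $m \geq 1$, there is a smoothly embedded sphere in $Z$ whose class $v'$ satisfies $v'^2 = 0$ and $v' \equiv v \pmod{m}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:Wall} to the decomposition $Z = N_0 \# (S^2 \times S^2)$. It shows that $E_{a,z}$ and $E_{b,z}$ are induced by diffeomorphisms of $Z$ whenever $z \in H_2(N_0;\Z)$ has even square.

Let $\ell$ be the product of the primes other than $3$ that divide $m$, and set $z = \ell(e_1 - e_2)$. Then $v \cdot z = 0$, $v \cdot b = 8$ and $z^2 = -2\ell^2$. Hence
\[
E_{b,z}(v) = 8a + \mu b + y, \qquad \mu = 9 + 8\ell^2,
\]
for some $y \in H_2(N_0;\Z)$. Since this class has square zero, $y^2 = -16\mu$. The integer $\mu$ is not divisible by $3$ and is congruent to $9$ modulo $\ell$, so it is prime to $m$. Choose $\nu$ with $\mu\nu \equiv 1 \pmod{m}$. Then
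\[
E_{a,\nu y}(\mu b) = \mu b + \mu\nu y + 8\mu^2\nu^2 a \equiv E_{b,z}(v) \pmod{m}.
\]
The class $\mu b$ is represented by an embedded sphere of square zero, obtained by tubing together $\mu$ parallel copies of a factor of $S^2 \times S^2$. Therefore so is $v' = E_{b,z}^{-1}E_{a,\nu y}(\mu b)$, and $v' \equiv v \pmod{m}$.
\end{proof}

Let $G \subset \M(X)$ be the subgroup generated by $\rho$ and the classes $t_{A,i}$ and $t_{B,i}$. It is finitely generated and contains every $f(x)$.

\begin{proposition}\label{P:Dies}
Every homomorphism from $G$ to a finite group sends $f(v)$ to the identity.
\end{proposition}

\begin{proof}
Let $\pi$ be a homomorphism from $G$ to a group of order $m$. Apply Lemma \ref{L:Approx} with modulus $2m$ to obtain $v'$. Since $2H_2(Z;\Z) \subset \Lambda$, we have $v - v' \in m\Lambda$. The exponents in \eqref{E:Theta} for $v$ and $v'$ are therefore congruent modulo $m$, which gives
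\[
\pi(\theta_A(v)) = \pi(\theta_A(v')), \qquad \pi(\theta_B(v)) = \pi(\theta_B(v')).
\]
Thus $\pi(f(v)) = \pi(f(v'))$, and $f(v') = 1$ by Proposition \ref{P:Spherical}.
\end{proof}

\section{Proof of the Main Theorem}\label{S:Proof}

It remains to show that $f(v)$ is non-trivial. Define
\[
K = 2a + 2b - (e_1 + \cdots + e_k), \qquad c = K + 2B.
\]
The class $c$ is characteristic, so it is the real first Chern class of a \spinc{} structure $\s$ on $X$. We have $c^2 = 8 - k$ and $\mathrm{sign}(X) = -k$, hence $d(\s) = -1$. From \eqref{E:v} we calculate
\begin{equation}\label{E:Products}
c \cdot v = 34 - 36 = -2, \qquad c \cdot A = 2, \qquad c \cdot B = 0.
\end{equation}
In particular $c \cdot (D + v) = 0$, so both $\rho_A(v)$ and $\rho_B(v)$ fix $\s$.

\begin{proposition}\label{P:Nonzero}
The invariant $\SW_\s(f(v))$ is odd.
\end{proposition}

\begin{proof}
Set $\s_A = \theta_A(v)^{-1}\s$ and $\s_B = \theta_B(v)^{-1}\s$. Both are fixed by $\rho$. By \eqref{E:Eichler} and \eqref{E:Products}, their first Chern classes are
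\[
E_{A,-v}(c) = K - 2v + 2(B - A), \qquad E_{B,-v}(c) = K.
\]
The components of these classes in the span of $a$ and $b$ are
\[
u_A = -14a - 16b, \qquad u_B = 2a + 2b,
\]
and both have positive square. The twist $\rho$ is supported away from the summand that carries $a$ and $b$. Theorem \ref{T:Neck} therefore provides empty paths for $(\rho, \s_A, u_A)$ and $(\rho, \s_B, u_B)$.

Push these paths forward by $\theta_A(v)$ and $\theta_B(v)$ respectively. We obtain empty paths for $(\rho_A(v), \s, \omega_A)$ and $(\rho_B(v), \s, \omega_B)$, where
\[
\omega_A = E_{A,v}(u_A) = u_A + 254A, \qquad \omega_B = E_{B,v}(u_B) = u_B - 34B.
\]
Since $u_A$ and $u_B$ are orthogonal to $D$, the classes $\omega_A$ and $\omega_B$ are orthogonal to $D + v$. Finally,
\[
\omega_A \cdot \omega_B = -60 - 254 \cdot 34 < 0.
\]
The result follows from Proposition \ref{P:Odd} with $h_1 = \rho_A(v)$, $h_2 = \rho_B(v)$ and $u = D + v$.
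\end{proof}

We can now prove the theorem stated in the introduction.

\begin{maintheorem}
Let $N$ be a closed, negative definite, smooth 4-manifold with $b_1(N) = 0$ that has a simply connected connected summand $N_0$ with $b_2(N_0) \geq 9$. Let $X = N \# 2(S^2 \times S^2)$. Then $\M(X)$ contains an element $f$ of infinite order that is killed by every homomorphism to a finite group and by every finite dimensional representation. Moreover, $\Res(X)$ surjects onto a free abelian group of infinite rank.
\end{maintheorem}

\begin{proof}
Let $f = f(v)$. It has infinite order by Lemma \ref{L:Hom} and Proposition \ref{P:Nonzero}. Any homomorphism from $\M(X)$ to a finite group can be restricted to $G$, hence $f \in \Res(X)$ by Proposition \ref{P:Dies}.

Let $\phi$ be a finite dimensional representation of $\M(X)$ over a field. The group $\phi(G)$ is finitely generated and linear, so it is residually finite by Mal'cev's theorem \cite{Malcev}. Proposition \ref{P:Dies} shows that $\phi(f)$ is trivial in every finite quotient of $\phi(G)$. Thus $\phi(f) = 1$.

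The group $\M(X)$ acts on the set of \spinc{} structures by affine transformations over the finitely generated abelian group $H^2(X;\Z)$. The group of all such transformations is residually finite, hence $\Res(X) \subset \T(X)$. By Lemma \ref{L:Hom}, there is a homomorphism
\[
\SW = (\SW_{\s'})_{\s'} : \Res(X) \to \bigoplus_{d(\s') = -1} \Z.
\]
Let $g_j = \theta_A(jv)$ for $j \in \Z$. The \spinc{} structures $g_j\s$ are distinct, since their first Chern classes are $c + 2jv + 2jA$. The conjugate $g_jfg_j^{-1}$ lies in $\Res(X)$. Pushing forward the two empty paths of Proposition \ref{P:Nonzero} by $g_j$ shows that $\SW_{g_j\s}(g_jfg_j^{-1})$ is odd. The image of $\SW$ is therefore not contained in any finite partial sum. It is a subgroup of a free abelian group, so it is free abelian of infinite rank.
\end{proof}

Taking $N = (n-2)\CPb$ gives $X \cong 2\CP \# n\CPb$, which proves the last sentence of Theorem \ref{T:Main}. Whenever $X$ is simply connected, the elements of $\Res(X)$ act trivially on homology and are therefore continuously isotopic to the identity \cite{Perron, Quinn, GGHKP}. In this case every non-trivial element of $\Res(X)$ is an exotic diffeomorphism.

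\begin{remark}
The hypothesis $b^+(X) = 2$ is essential to the method. When $b^+(X) \geq 3$, the counts $n(\alpha)$ depend only on the endpoints of $\alpha$. They then define a homomorphism from all of $\M(X)$ to a semidirect product of $\bigoplus_{\s}\Z$ with a group of affine transformations and signs. This semidirect product is residually finite, so the counts vanish on $\Res(X)$. We do not know whether $\M(X)$ can fail to be residually finite for a simply connected $X$ with both $b^+(X) \geq 3$ and $b^-(X) \geq 3$.
\end{remark}

\end{document}
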